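\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\newcommand{\sect}[1]{\vskip24pt\noindent{\bf #1}\par\nobreak}
\newcommand{\state}[2]{\vskip5pt{\sc #1} {\em #2}\par}
\newcommand{\pf}{{\sl Proof.} }
\newcommand{\dist}{\mathop{\rm dist}}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf The quasisymmetric classification of unimodal maps}
\centerline{\bf with different critical exponents}
\vskip10pt

\sect{\S 0 Introduction}

Let ${\cal U}$ be the class of maps $f=h\circ Q_t$ of $[-1,1]$ into itself, where
$Q_t(x)=-|x|^t$, the {\em exponent} $t>1$ is a real number, and $h$ is an increasing
$C^3$-diffeomorphism of $[-1,0]$ onto $[-1,f(0)]$ with nonpositive Schwarzian
derivative. We always assume $f'(-1)>1$. Write $c_n=f^n(0)$, and let
$\omega=\omega(f)$ be the closure of the critical orbit.

A {\em renormalization interval} is a symmetric open interval which an iterate
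$f^q$, $q>1$, folds into its closure, fixing one endpoint. We list these intervals
as $J_1\supset J_2\supset\cdots$ and put $J_0=(-1,1)$. Let $F_m$ be the return map
to $J_m$, rescaled so that $F_m(\pm1)=-1$, and let $p_m$ be the period of $J_{m+1}$
under $F_m$. The map $f$ is {\em infinitely renormalizable} if the list is infinite.
It is then of {\em bounded type} if the $p_m$ are bounded, and a {\em Feigenbaum
map} if they all equal $2$.

An increasing homeomorphism $H$ of $[-1,1]$ is {\em quasisymmetric} if it sends any
two adjacent intervals of equal length to intervals of uniformly comparable length.
Jiang \cite{j1} records the following conjecture. The two exponents in it need not
agree.

\state{Conjecture 1 (Sullivan).}{A topological conjugacy between two infinitely
renormalizable maps in ${\cal U}$ is quasisymmetric.}

Jiang proved it for Feigenbaum maps in \cite{j1} and for bounded type in \cite{j2}.
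We determine exactly when it holds if the exponents differ. The set $\omega$ is
{\em uniformly perfect} if there is a constant $C$ such that, for every
$y\in\omega$ and $0<r\le1$, some $x\in\omega$ satisfies $r/C\le|x-y|\le r$. Our
results apply to all {\em persistently recurrent} maps. This class, defined in
\S1, contains the infinitely renormalizable maps and the Fibonacci maps.

\state{Theorem 1.}{Let $f$ and $g$ in ${\cal U}$ be persistently recurrent, with
arbitrary exponents, and let $H$ be a conjugacy between them. If $\omega(f)$ and
$\omega(g)$ are uniformly perfect, then $H$ is quasisymmetric on $[-1,1]$.}

\state{Theorem 2.}{Let $f$ and $g$ in ${\cal U}$ be persistently recurrent, with
different exponents, and let $H$ be a conjugacy between them. Then $H$ is
quasisymmetric if and only if $\omega(f)$ and $\omega(g)$ are uniformly perfect.}

\state{Corollary 1.}{(a) Conjecture 1 holds whenever $|J_{m+1}|/|J_m|$ is bounded
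away from zero for both maps. For all exponents, this covers every bounded type and
also the unbounded types described in \S3.

(b) For every pair of exponents $t\ne s$, Conjecture 1 has a counterexample with
these exponents.}

Clark and van Strien \cite[\S1.3]{cs} point out that it was unknown whether
Fibonacci maps of two different large degrees are quasisymmetrically conjugate.
They are.

\state{Corollary 2.}{There is $t_0$ such that any two Fibonacci maps in ${\cal U}$
with exponents at least $t_0$ are quasisymmetrically conjugate.}

The proofs use real methods only. We first show, for any combinatorics, that it is
enough to control $H$ at the points of $\omega$. When $\omega$ is uniformly
perfect, we surround each of its points by a nest of intervals whose geometry is
the same for $f$ and $g$ up to constants. For the converse, an annulus around $0$
that misses $\omega$ can be pulled back through the critical point indefinitely.
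Each pullback divides its modulus by $t$ for $f$ and by $s$ for $g$, and a
quasisymmetric map cannot absorb the discrepancy.

We do not settle Conjecture 1 when the exponents are equal, are not an even
integer, and a postcritical set fails to be uniformly perfect. Lemma 2 reduces that
case to an estimate at the points of $\omega$.

For a common even integer exponent, quasisymmetric rigidity is known for all
combinatorics, by complex methods. After Sullivan's work on bounded type \cite{su},
it was proved by Lyubich \cite{ly} and Graczyk and \'Swi\c atek \cite{gs} for
quadratic polynomials, by Kozlovski, Shen and van Strien \cite{kss} in higher
degree, and by Clark and van Strien \cite{cs} for $C^3$ maps. The last paper also
notes that Fibonacci maps of degree $2$ and of degree at least $4$ are not
quasisymmetrically conjugate. The results closest to Theorem 1 give quasisymmetry
on the postcritical set. They are due to Shen \cite{sh}, for essentially bounded
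geometry (see also \cite[\S1.1]{cs}), and to Nowicki and van Strien
\cite[\S5]{ns}, for Fibonacci maps. For critical circle maps, Estevez and de Faria
\cite{ef} allow different real exponents with no geometric hypothesis. Theorem 2
shows that the interval behaves differently.

Several of our tools are borrowed. Lemmas 3 to 7 are in the spirit of the analysis
of essentially bounded geometry in \cite{ly,sh}. The use of the last child in
Lemma 3 comes from the enhanced nest of \cite{kss}, and the shrinking of successive
children in Lemma 4 is used in \cite{bss}. Lemma 2 uses a real version of the
expansion of the hyperbolic metric off the postcritical set \cite{mc}.

\sect{\S 1 The proof of Theorem 1}

We fix notation, quote four known estimates, and then prove eight lemmas. The
letters $C$ and $\kappa$ denote large and small positive constants which depend
only on $f$, $g$ and any parameter $\delta$ or $K$ in the hypotheses. We write
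$a\asymp b$ if $\kappa\le a/b\le C$. An interval $A$ is {\em $\delta$-well inside}
$T$ if both components of $T\setminus A$ have length at least $\delta|A|$. We omit
$\delta$ when it is one of our constants. A point $y\in T$ is {\em centered} in $T$
if $\dist(y,\partial T)\ge\kappa|T|$.

If $T$ is an open interval and $f^n(x)\in T$, let $T_i$ be the component of
$f^{i-n}(T)$ containing $f^i(x)$. We call $T_0,\dots,T_n$ a {\em chain}, and $T_0$
a {\em pullback} of $T$ of {\em time} $n$. The {\em order} of the chain is the
number of $i<n$ with $0\in T_i$.

A symmetric open interval $I$ is {\em nice} if the orbits of its endpoints never
enter it. Two pullbacks of a nice interval are disjoint, or the one of larger time
lies in the other. Those containing $0$ are nice. The {\em landing domain} $L_x(I)$
is the pullback along the orbit of $x$ up to its first visit to $I$, so that
$L_x(I)=I$ for $x\in I$. {\em Return domains} are defined in the same way by first
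returns of points of $I$. A pullback of positive time that meets $I$ lies in a
return domain. The return domain containing $0$ is the {\em central domain} $I^1$.
We put $I^0=I$ and $I^{n+1}=(I^n)^1$.

A {\em child} of $I$ is a pullback that contains $0$ and whose chain has order one.
The map $f$ is {\em persistently recurrent} if $0$ is not periodic, $\omega$ is a
minimal set, and the children of each nice interval have bounded times. For such a
map all periodic points are repelling, the preimages of $0$ are dense, and $\omega$
is a Cantor set \cite{ms,sv}. By minimality, every point of $\omega$ returns to
every nice interval. The conjugacy $H$ is odd, and it carries all the objects just
defined for $f$ to those for $g$.

\vskip5pt
(A) {\em Koebe principle} \cite[Ch.~IV]{ms}. Let $A_i\subset T_i$ be two chains,
with $A_n$ $\delta$-well inside $T_n$. If the chain $T_i$ has order zero, then on
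$A_0$ the distortion of $f^n$ is at most $C(\delta)$, and
$|D^2f^n/Df^n|\le C(\delta)/|A_0|$. If it has order at most $r$, then $A_0$ is
$\delta'$-well inside $T_0$, where $\delta'=\delta'(\delta,r)>0$ tends to infinity
with $\delta$.

(B) {\em Real bounds for the principal nest} \cite{ma,sv}. If $I$ is nice and the
first return of $0$ to $I^{n-1}$ is not in $I^n$, then $I^{n+1}$ is well inside
$I^n$.

(C) {\em Real bounds for renormalization} \cite{su,ma}, \cite[Ch.~VI]{ms}. If
$J_m$, $m\ge1$, has period $q$, then $f^{q-1}$ maps a neighborhood of $f(J_m)$
diffeomorphically onto an interval which contains $J_m$ well inside.

(D) {\em Yoccoz's lemma} \cite[Appendix B]{fm}. Let $A_1,\dots,A_{l+1}$ be
consecutive intervals of total length at most $1$. Let $\phi$ be a diffeomorphism
with negative Schwarzian derivative and $\phi(A_i)=A_{i+1}$ for $i\le l$. Suppose
$|A_1|,|A_l|\ge\delta$, and that $\phi'$, $1/\phi'$, $|\phi''|$ are at most
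$1/\delta$. Then $|A_i|\asymp\min(i,l+1-i)^{-2}$ for $i\le l$, with constants
depending only on $\delta$.

\state{Definition 1.}{We say that $H$ is $K$-controlled at $y$ on a set $S$ if, for
all $x,x'\in S\setminus\{y\}$, the numbers
\[ a=\log\frac{|x-y|}{|x'-y|},\qquad
   \tilde a=\log\frac{|H(x)-H(y)|}{|H(x')-H(y)|} \]
satisfy $|\tilde a|\le K(1+|a|)$ and $|a|\le K(1+|\tilde a|)$. If $S$ is not
mentioned, it is $[-1,1]$.}

A quasisymmetric map and its inverse distort ratios of distances by at most a
power, so such a map is $K$-controlled at every point, for one $K$. Conversely,
taking $a=0$ shows that a map which is $K$-controlled at a dense set of points is
quasisymmetric. Taking $a=0$ and using monotonicity also shows that control at $y$
gives
\begin{equation}\label{order}
|x-y|\le|x'-y|\ \Longrightarrow\ |H(x)-H(y)|\le e^K|H(x')-H(y)|.
\end{equation}
A change of coordinates with bounded distortion changes $a$ or $\tilde a$ by a
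bounded amount.

\state{Lemma 1.}{Let $X_0=[-1,1]$, and let $X_1\supset X_2\supset\cdots$ be open
intervals containing $y$. Suppose that, for $i\ge1$, the point $y$ is centered in
$X_i$ and $X_{i+1}$ is well inside $X_i$, and that the same is true of their images
under $H$. If $H$ is $K$-controlled at $y$ on $\overline X_i\setminus X_{i+1}$ for
every $i\ge0$, then $H$ is $C$-controlled at $y$.}

\pf The intervals shrink geometrically to $y$. Take
$x\in\overline X_i\setminus X_{i+1}$ and $x'\in\overline X_j\setminus X_{j+1}$ with
$i<j$. Insert between $x$ and $x'$ one endpoint of each of $X_{i+1},\dots,X_j$.
This writes $a$ and $\tilde a$ as sums of $j-i+1$ terms $a_l$ and $\tilde a_l$, with
$|\tilde a_l|\le K(1+|a_l|)$. Centering gives $a_l\ge-C$ and
\[ a\ge\log(|X_{i+1}|/|X_j|)-C\ge\kappa(j-i)-C. \]
Hence $\sum(1+|a_l|)\le C(1+|a|)$, and so $|\tilde a|\le C(1+|a|)$. The other
inequality is symmetric. \hfill$\Box$

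The next lemma makes no assumption on the geometry of $\omega$.

\state{Lemma 2.}{If $H$ is $K$-controlled at every point of $\omega$, then $H$ is
quasisymmetric.}

\pf The points $\pm1$ are also controlled, because the successive preimages of $0$
approach $-1$ geometrically for both maps. Put $Z=\omega\cup\{-1,1\}$, a forward
invariant set. Give each gap $(u,u')$ of $Z$ its hyperbolic metric, in which
$\tau(x)=\log\frac{x-u}{u'-x}$ is an isometric coordinate.

If $x$ is in the left half of the gap, control at $u'$ gives
$H(u')-H(x)\asymp H(u')-H(u)$. On this half, therefore, the hyperbolic coordinates
of $x$ and $H(x)$ equal
\[ \log\frac{x-u}{u'-u}\quad\mbox{and}\quad\log\frac{H(x)-H(u)}{H(u')-H(u)} \]
up to bounded errors. Using control at $u$, and treating the right half in the same
way, we find that $H$ is a quasi-isometry on each gap, with uniform constants.

Let $B(w)$ and $B'(w)$ be the open hyperbolic balls of radii $\Lambda$ and
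$2\Lambda$ about a point $w\notin Z$. Fix $\Lambda$ so large that $H(B(w))$ contains
the unit ball about $H(w)$, and $H(B'(w))$ contains the unit neighborhood of
$H(B(w))$. The hyperbolic diameter of $H(B'(w))$ is at most $C$.

We claim that $H$ is $C$-controlled at $w$ on the complement of $B(w)$. Let $z$ be
the endpoint of the gap nearest to $w$. For $x\notin B(w)$ we have
$|x-w|\ge\kappa|w-z|$. We also have $|H(x)-H(w)|\ge\kappa|H(w)-H(z)|$, by the choice
of $\Lambda$ and control at the other endpoint. Let $x^*$ be whichever of $x$ and
$w$ is farther from $z$. The triangle inequality and (\ref{order}) give
\[ |x-w|\asymp|x^*-z|,\qquad |H(x)-H(w)|\asymp|H(x^*)-H(z)|. \]
So the claim follows from control at $z$.

Now let the orbit $y_n=f^n(y)$ avoid $Z$. Such points $y$ are dense, by Baire's
theorem. A gap contains no critical value of any iterate, so its chains have order
zero. Let $T_n\subset T_n'$ be the pullbacks of $B(y_n)\subset B'(y_n)$ that contain
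$y$. By (A), $f^n$ has bounded distortion on $T_n'$, the point $y$ is centered in
$T_n$, the interval $T_n$ is well inside $T_n'$, and $|T_n|\asymp|T_n'|$. The same
statements hold for $g$ and the images under $H$.

Since $f$ has negative Schwarzian derivative, its inverse branches contract the
hyperbolic metrics of the gaps. Thus $T_n$ and $T_n'$ decrease with $n$. They shrink
to $y$, because the preimages of $0$ are dense. Put $n_1=0$, let $n_{i+1}$ be the
first $n>n_i$ with $T_n'\subset T_{n_i}$, and set $X_i=T_{n_i}$. These intervals
satisfy the geometric hypotheses of Lemma 1. The claim gives control on
$X_0\setminus X_1$.

For $i\ge1$ put $m=n_{i+1}-1$. Then $T_m\subset X_i$ and $T_m'\not\subset X_i$, so
$|T_m|\asymp|X_i|$ and $|H(T_m)|\asymp|H(X_i)|$. It is therefore enough to prove
control on $\overline T_m\setminus T_{m+1}$. The distance from $B(y_m)$ to $0\in Z$
is at least $\kappa|B(y_m)|$. Hence $f^{m+1}$ has bounded distortion on $T_m$, and
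likewise $g^{m+1}$ on $H(T_m)$. The map $f^{m+1}$ sends
$\overline T_m\setminus T_{m+1}$ into the complement of $B(y_{m+1})$, where the
claim applies. By Lemma 1, $H$ is $C$-controlled at $y$. \hfill$\Box$

\vskip5pt
We now turn to the geometry of a single map. Let $I$ and $W$ be nice, with
$I^1\subset W\subset I$. Then
\begin{equation}\label{extend}
\mbox{each landing branch to $W$ extends to a diffeomorphism onto $I$.}
\end{equation}
Indeed, an earlier member of the chain of $I$ that contained $0$ would lie in
$I^1\subset W$.

\state{Definition 2.}{An interval $V$ is $\delta$-spacious if it is the central
domain of a nice interval $I$ and is $\delta$-well inside $I$.}

By (\ref{extend}) and (A), the landing branches to a spacious $V$ have bounded
distortion. A return branch is $f$ followed by a landing branch. The chain of $I$
along a return branch has order at most one and begins inside $V$. So every return
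domain of $V$ is well inside $V$, and $V^1$ is again spacious.

Each renormalization level starts as follows. Rescale $J_m$ to $(-1,1)$ and write
$F=F_m$. There is no attracting fixed point, so $F(0)>0$, and (C) gives
$|F'(x)|\asymp|x|^{t-1}$. Let $\alpha$ be the positive fixed point of $F$. It is
repelling, so $\alpha\ge\kappa$. Since $F$ maps $[\alpha,1]$ onto $[-1,\alpha]$, we
also have $1-\alpha\ge\kappa$. Put $D_1=(-\alpha,\alpha)$, and let $D_{i+1}$ be the
preimage of $D_i$ in $(-1,0)$. These are consecutive intervals tending to $-1$.
Define $k$ by $F^2(0)\in D_k$.

If $k=1$, then $D_1=J_{m+1}$. If $k>1$, then $F^2$ maps an interval adjacent to
$\alpha$, and its mirror image, diffeomorphically onto $D_1$. These are return
domains of length at least $\kappa$, so the central domain of $D_1$ is spacious.

{\em In Lemmas 3 to 7 we assume that $\omega$ is uniformly perfect.}

\state{Lemma 3.}{There is $\varepsilon>0$ such that $|I^1|\ge\varepsilon|I|$ for
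every nice interval $I$.}

\pf Let $\Gamma$ be the child of $I$ with the largest time $\sigma$. We claim that
$f^\sigma(\omega\cap\Gamma)\subset I^1$. Otherwise some $x\in\omega\cap\Gamma$ is
sent into a noncentral return domain $A$, with return time $\rho$. Let $A'$ be the
component of $f^{-\sigma}(A)$ containing $x$, and let $n\ge0$ be minimal with
$c_n\in A'$. By minimality of $n$, the pullback of $A'$ along $c_0,\dots,c_n$ is a
child of $I$ of time $n+\sigma+\rho$. This is a contradiction.

Hence $\omega\cap\Gamma$ lies in the component $\Gamma'$ of $f^{-\sigma}(I^1)$
containing $0$. If $|I^1|/|I|$ were very small, (A) would make $|\Gamma'|/|\Gamma|$
very small, contrary to uniform perfectness at $0$. \hfill$\Box$

\state{Lemma 4.}{At most $C$ return domains of a $\delta$-spacious interval $V$ meet
$\omega$.}

\pf A noncentral return domain that meets $\omega$ gives a child of $V$, by pulling
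it back along the critical orbit from its first visit. Different domains give
different times. So it suffices to bound the number $n$ of children
$\Gamma_1\supset\cdots\supset\Gamma_n$, listed by their times
$\sigma_1<\cdots<\sigma_n$.

The first return of $0$ to $\Gamma_i$ takes at least $\sigma_i$ steps, since
otherwise an intermediate member of its chain would contain $\Gamma_i$. It follows
that $f^{\sigma_i}(\Gamma_i^1)$ lies in a landing domain of $\Gamma_i$. Thus
$f^{\sigma_i}(\Gamma_i^1)$ and $f^{\sigma_i}(\Gamma_{i+1})$ both lie in pullbacks of
$V$ of positive time, and hence in return domains of $V$. By (A), the larger
interval $W$ of $\Gamma_i^1$ and $\Gamma_{i+1}$ is well inside $\Gamma_i$. Applying
(\ref{extend}) to $W\subset\Gamma_i$, we see that $L_x(\Gamma_{i+1})$ is well inside
$L_x(\Gamma_i)$ for every $x\in\omega$.

Take $x=c_{\sigma_n}$. Then $L_x(\Gamma_1)\subset V$, so $L_x(\Gamma_n)$ is
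$\Delta_n$-well inside $V$, where $\Delta_n$ grows exponentially with $n$. This
interval contains $f^{\sigma_n}(\Gamma_n^1)$. By (A), the ratio
$|\Gamma_n^1|/|\Gamma_n|$ is less than $\varepsilon$ once $n$ exceeds a constant.
Lemma 3 therefore bounds $n$. \hfill$\Box$

\state{Lemma 5.}{Let $V=I^1$ be $\delta$-spacious, and put $U=V^1$.

(a) Every return domain of $U$ that meets $\omega$ has length at least $\kappa|V|$.

(b) Every landing domain of $U$ that meets $\omega\cap V$ has length at least
$\kappa|V|$. Consequently every point of $\omega\cap V$ is centered in $V$.

(c) More generally, let $W\supset V$ be nice and $\delta$-well inside an interval
$T$. Suppose that $T$ lies in a nice interval of length at most $|V|/\delta$, and
that every pullback of $T$ of positive time which contains $0$ lies in $I$. Then
every landing domain of $U$ that meets $\omega\cap W$ has length at least
$\kappa|V|$.}

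\pf (a) For a point $p$ and a set $S$, let $\nu(p,S)$ be the number of integers $i$
such that $2^i\le|x-p|<2^{i+1}$ for some $x\in\omega\cap S$. Let $E$ be either $V$ or
$U$. Boundedly many return domains of $E$ meet $\omega$, and each is well inside
$E$. Hence $\nu(p',E)\le C$ for both endpoints $p'$ of $E$.

Let $A$ be a return domain of $E$, and $p$ an endpoint of $A$. The return branch
sends $p$ to an endpoint $p'$ of $E$, and $\omega\cap A$ into $\omega\cap E$. It is
$Q_t$ followed by a map of bounded distortion, and $u\mapsto u^{1/t}$ is
quasisymmetric on $[0,\infty)$. So two points of $A$ on the same side of $0$ as $p$
are at comparable distances from $p$ whenever their images are at comparable
distances from $p'$. Any point of $A$ on the other side of $0$ is at distance
$\asymp|A|$ from $p$. Thus $\nu(p,A)\le C$. The same bound follows for every
$p\notin A$, because $|x-p|=|x-e|+|e-p|$ for $x\in A$, where $e$ is the endpoint of
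$A$ nearest to $p$.

Now let $A$ be a return domain of $U$ containing a point $y\in\omega$, and let $p$
be an endpoint of $A$. The set $\omega\cap V$ is covered by boundedly many return
domains of $U$ and noncentral return domains of $V$. None of them contains $p$, so
$\nu(p,V)\le C$. On the other hand, for $C|A|\le r\le\kappa|U|$, uniform perfectness
at $y$ gives a point of $\omega\cap V$ at distance $\asymp r$ from $p$. Therefore
$|A|\ge\kappa|U|\ge\kappa\varepsilon|V|$.

(c) Let $Y\ne U$ be such a landing domain. Choose $c_n\in Y$, and let $j<n$ be the
last time with $c_j\in U$. The pullback of $Y$ along $c_j,\dots,c_n$ is a return
domain $A$ of $U$ that meets $\omega$. Consider the chain $T_j,\dots,T_n=T$ along
the same orbit. Going backward from $T_n$, the successive members that contain $0$
lie in $I$, in $V$, and in $U$. The third case cannot occur at an index between $j$
and $n$, by the choice of $j$. So the order is at most three.

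The interval $T_j$ lies in the nice interval of the hypothesis, so
$|T_j|\le|V|/\delta$. If $|Y|/|V|$ were very small, then $Y$ would be $\Delta$-well
inside $T$ with $\Delta$ very large. By (A), $|A|/|T_j|$ would be very small,
contrary to (a).

(b) Apply (c) with $W=V$ and $T=I$, using Lemma 3. A point of $\omega\cap V$ then
lies in a return domain of length at least $\kappa|V|$, and this domain is well
inside $V$. \hfill$\Box$

\state{Lemma 6.}{At each renormalization level, $k\le C$. Put $M=D_1$ if $k=1$, and
let $M$ be the central domain of $D_1$ if $k>1$. Every landing domain of $M$ that
meets $\omega\cap J_m$ has length at least $\kappa|J_m|$ and lies at distance at
least $\kappa|J_m|$ from $\partial J_m$.}

\pf Rescale $J_m$ to $(-1,1)$, and suppose first that $k>1$. By Lemma 3,
$|M|\ge\kappa$. Since $F(M)\subset(\alpha,1)$, the interval $F^2(M)$ has length at
least $\kappa$. It lies in $D_k$ and has left endpoint $F^2(0)$. Hence
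$|D_k|\ge\kappa$ and $F^2(0)\le-\alpha-\kappa$.

We have $F'(-1)>1$. By the minimum principle for maps with negative Schwarzian
derivative, $\{x\in[-1,0):F'(x)\ge1\}$ is an interval containing $-1$. So
$|D_{i+1}|>|D_i|$ implies $|D_i|>\cdots>|D_1|$. It follows that
$|D_i|\ge\min(|D_1|,|D_k|)\ge\kappa$ for $i\le k$. Thus $k\le C$.

For every value of $k$, the set $\omega\cap J_m$ lies in $[F^2(0),F(0)]$, and hence
in the intervals $\pm D_i$ with $i\le k+1$. The bound on $|F'|$ gives
$|D_i|\ge\kappa$ for $i\le k+2$. This proves the assertion about distance, and
finishes the case $k=1$.

For $k>1$, put $b=\min(F(0),-F^2(0))$ and $T=(-b,b)$. Since
$F(0)-\alpha=F(0)-F(\alpha)\ge\kappa$, the interval $D_1$ is well inside $T$. We have
$F^2(\overline D_1)\supset\overline D_1$. So, for $n\ge1$, the set
$F^n(\overline D_1)$ contains $F(0)$ or $F^2(0)$, and neither point is in $T$. A
pullback of $T$ of positive time that contains $0$ is symmetric, and must therefore
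lie in $D_1$.

Lemma 5(c), with $I=W=D_1$ and $V=M$, now bounds from below the landing domains of
$M^1$ that meet $\omega\cap D_1$. The landing domains of $M$ are larger. Any other
landing domain of $M$ that meets $\omega\cap J_m$ is sent onto one of these by at
most $k$ iterates of $F$, so it too has length at least $\kappa$. \hfill$\Box$

\vskip5pt
Let $V$ be spacious, and let $G:V^1\to V$ be its central return branch. Let
$N\ge1$ be the least integer with $G(0)\notin V^N$, or $N=\infty$ if there is none.
Then $V^j=G^{-1}(V^{j-1})$ for $1\le j\le N$. If $N=\infty$, the interior of
$\bigcap V^j$ is the next renormalization interval, and it contains $\omega\cap V$.
If $N<\infty$, call the two components of $V^j\setminus V^{j+1}$ the {\em pieces of
level $j$}, for $0\le j<N$, and count $V^N$ as one more piece. For $1\le j<N$, the
map $G$ sends a piece of level $j$ diffeomorphically onto a piece of level $j-1$.

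\state{Lemma 7.}{Let $V$ be $\delta$-spacious. If $N=\infty$, then
$|\bigcap V^j|\ge\kappa|V|$. If $N<\infty$, then $V^N$ is spacious and
$|V^N|\ge\kappa|V|$. Moreover, a piece of level $j$ has length
\[ \asymp\ |V|\,\min(j+1,N-j)^{-2}, \]
and $G^j$ has bounded distortion on it.}

\pf Normalize so that $|V|=1$. We have $|V^1|\ge\varepsilon$. The interval $G(V^1)$
joins $G(0)$ to an endpoint of $V$, so Lemma 5(b) gives $|G(V^1)|\ge\kappa$. By (A),
\[ |G'(x)|\asymp|x|^{t-1},\qquad |G''(x)/G'(x)|\le C/|x|\qquad\mbox{on } V^1. \]
If $d=|G(0)|$ were very small, $G$ would be a contraction of $[-2d,2d]$ into itself.
There is no attracting cycle, so $|G(0)|\ge\kappa$. This settles the case
$N=\infty$.

Suppose $N<\infty$. Then $|V^{N-1}|\ge\kappa$, and Lemma 3 gives
$|V^{N+1}|\ge\kappa$. The interval $G(V^{N+1})$ lies in a landing domain of $V^N$
other than $V^N$, and hence in a piece of level $N-1$. These pieces therefore have
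length at least $\kappa$, and $V^N$ is spacious. The pieces of level $0$ have length
at least $\kappa$ because $V^1$ is well inside $V$. On $V^1\setminus V^N$ we have
$|G'|\asymp1$ and $|G''|\le C$, so the pieces of level $1$, if any, have length at
least $\kappa$ as well.

Now apply (D) to the pieces on the side of $0$ that contains $G(\partial V^1)$. This
gives the lengths. The distortion is bounded because the successive images of a
piece are disjoint. \hfill$\Box$

\state{Lemma 8.}{If $\omega(f)$ and $\omega(g)$ are uniformly perfect, then $H$ is
$C$-controlled at every point of $\omega(f)$.}

\pf We make a decreasing list of nice intervals, beginning with $J_0$. The interval
$J_m$ is followed by the interval $M$ of Lemma 6. Either $M=J_{m+1}$, or $M$ is
spacious and we call it a {\em head}. A head $V$ with $N=\infty$ is followed by the
next renormalization interval. A head with $N<\infty$ is followed by $V^1$, then by
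$V^N$ if $N>1$, and then by the new head $V^{N+1}$.

By (B), all heads are spacious with one constant. Hence so are the intervals $V^1$
and $V^N$. The bound (C) and Lemmas 5, 6 and 7 give the following for each interval
$M$ in the list and its successor $M'$.

(i) The landing branches to $M$ at points of $\omega$ have bounded distortion, and
every point of $\omega\cap M$ is centered in $M$.

(ii) Unless $(M,M')$ is a pair $(V^1,V^N)$, every landing domain of $M'$ that meets
$\omega\cap M$ is well inside $M$ and has length at least $\kappa|M|$.

The list is defined combinatorially, so the same statements hold for its image
under $H$ and the map $g$.

Fix $y\in\omega$. We apply Lemma 1 to the intervals $L_y(M)$, with further intervals
inserted as below. By (i), $y$ is centered in each $L_y(M)$. In case (ii), $L_y(M')$
is well inside $L_y(M)$, and $|x-y|\asymp|L_y(M)|$ for every $x$ in
$\overline{L_y(M)}\setminus L_y(M')$. The same holds after applying $H$. So $a$ and
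$\tilde a$ are both bounded on this set.

It remains to pass from $L_y(V^1)$ to $L_y(V^N)$ when $N>1$. Suppose we have an
interval $X\ni y$ and an iterate $\phi:X\to V^1$ which extends to a diffeomorphism
onto $V$. Suppose also that the orbit of $y$ does not visit $V^N$ before the time of
$\phi$. By (\ref{extend}), $X=L_y(V^1)$ is such an interval. The map $\phi$ has
bounded distortion on $X$. Put $z=\phi(y)$.

If $z\in V^N$, the next interval is $\phi^{-1}(V^N)=L_y(V^N)$. By Lemma 7, $V^N$ is
well inside $V^1$ and has comparable length, so we argue as in case (ii).

Otherwise $z$ lies in a piece $A$ of level $j\ge1$. Let $Y$ be the landing domain of
$V^1$ containing $G^j(z)$. Its landing branch extends to a diffeomorphism onto $V$.
The domain of this extension lies in a noncentral return domain of $V$, and hence
in $G^j(A)$. Let $B\subset A$ be the preimage of $Y$ under $G^j$. Then an iterate
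maps $B$ onto $V^1$ and extends, within $A$, to a diffeomorphism onto $V$. So $B$ is
well inside $A$, and $z$ is centered in $B$ by (i). Lemmas 5(b) and 7 give
$|B|\asymp|A|$.

We take $\phi^{-1}(B)$ as the next interval. It has the properties assumed of $X$.
The process stops after finitely many steps, because the orbit of $y$ enters $V^N$.
To obtain control for this step, it suffices to show that
\begin{equation}\label{linear}
\frac{|x-z|}{|V|}\asymp\frac{|H(x)-H(z)|}{|H(V)|}
\qquad\mbox{for } x\in\overline{V^1}\setminus B .
\end{equation}
By Lemma 7, applied to both maps, adjacent pieces have comparable lengths, and every
piece $P$ satisfies $|P|/|V|\asymp|H(P)|/|H(V)|$. If a whole piece lies between $x$
and $z$, then $|x-z|$ is comparable to the total length of the whole pieces between
them, and likewise for the images. If not, then $|x-z|\asymp|A|$ and
$|H(x)-H(z)|\asymp|H(A)|$, since $z$ is centered in $B$ and $|B|\asymp|A|$, and the
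same holds for $g$. In both cases (\ref{linear}) follows.

All the hypotheses of Lemma 1 now hold, with constants independent of $y$.
\hfill$\Box$

Theorem 1 follows from Lemmas 8 and 2.

\sect{\S 2 The proof of Theorem 2}

Sufficiency is Theorem 1, so we prove necessity. Call a pair $0<r<R\le1$ an
{\em empty annulus} if no point of $\omega$ satisfies $r<|x|<R$. Its {\em modulus}
is $\ell=\log(R/r)$.

We use the following observation twice. If $T$ is an open interval and $n\ge1$ is
minimal with $c_n\in T$, then the chain of $T$ along $c_1,\dots,c_n$ has order zero.
Indeed, if the member containing $c_i$ contained $0$ for some $1\le i<n$, then
$c_{n-i}$ would be in $T$.

\state{Lemma 9.}{The set $\omega$ is uniformly perfect if and only if the moduli of
the empty annuli are bounded.}

\pf One direction is immediate. If $\omega$ is not uniformly perfect, there are
$y\in\omega$ and intervals $A\subset T\subset(-1,1)$, both with midpoint $y$, such
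that $\omega\cap T\subset A$ and $|T|/|A|$ is as large as we like. The first point
$c_n$, $n\ge1$, in $T$ lies in $A$. Pull back $A$ and $T$ along $c_0,\dots,c_n$. The
chain has order one, and $\omega$ is forward invariant. By (A), we obtain an empty
annulus of large modulus. \hfill$\Box$

Let $f$ and $g$ have exponents $t$ and $s$, and let $H$ be quasisymmetric. For an
empty annulus $(r,R)$ of $f$, put $\tilde\ell=\log(H(R)/H(r))$.

\state{Lemma 10.}{If $\ell\ge\log8$, there is another empty annulus with
\[ |\ell_1-\ell/t|\le C,\qquad |\tilde\ell_1-\tilde\ell/s|\le C. \]
The constant depends only on $f$, $g$ and $H$.}

\pf Let $n\ge1$ be minimal with $|c_n|<R$. Then $|c_n|\le r$. Let $(-r_1,r_1)$ and
$(-R_1,R_1)$ be the pullbacks of $(-2r,2r)$ and $(-R/2,R/2)$ along $c_0,\dots,c_n$.
By invariance of $\omega$, the annulus $(r_1,R_1)$ is empty.

The chain of $(-R,R)$ from $c_1$ has order zero. By (A), $f^{n-1}$ has bounded
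distortion on $f((-R_1,R_1))$. We have $|f^n(r_1)-c_n|\asymp r$ and
$|f^n(R_1)-c_n|\asymp R$. Therefore
\[ (R_1/r_1)^t\asymp R/r . \]
Quasisymmetry gives $H(2r)-H(r)\asymp H(r)$ and
$H(R)-H(R/2)\asymp H(R/2)\asymp H(R)$. So the same argument applies to $g$, and
gives
\[ \big(H(R_1)/H(r_1)\big)^s\asymp H(R)/H(r). \]
Taking logarithms proves the lemma. \hfill$\Box$

Suppose that $\omega(f)$ is not uniformly perfect. By Lemma 9 there are empty annuli
with $\ell\to\infty$. Fix $j\ge1$ and apply Lemma 10 $j$ times, which is possible
once $\ell$ is large. We get
\[ \ell_j=\ell/t^j+O(1),\qquad \tilde\ell_j=\tilde\ell/s^j+O(1). \]
The map $H$ is $K$-controlled at $0$ for some $K$. So, as $\ell\to\infty$, all limit
points of $\tilde\ell/\ell$ and of $\tilde\ell_j/\ell_j$ lie in $[K^{-1},K]$. The
quotient of the second ratio by the first tends to $(t/s)^j$. Hence
\[ K^{-2}\le(t/s)^j\le K^2\qquad\mbox{for every } j, \]
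which forces $t=s$. Thus $\omega(f)$ is uniformly perfect when $t\ne s$. The same
argument for $H^{-1}$ applies to $\omega(g)$. This completes the proof of Theorem 2.

\sect{\S 3 The proofs of the corollaries}

{\sl Proof of Corollary 1(a).} Since $F_m(0)>\alpha\ge\kappa$, the set $\omega$ has
a point at distance $\asymp|J_m|$ from $0$, for every $m$. If $|J_{m+1}|/|J_m|$ is
bounded below, the empty annuli have bounded moduli. Lemma 9 and Theorem 1 now
apply.

It remains to check the hypothesis for the types mentioned. Rescale $J_m$ to
$(-1,1)$, and write $F=F_m$, $p=p_m$. The periodic endpoint of $J_{m+1}$ is
repelling, so (A) and (C) give
\[ 1\le C\,|J_{m+1}|^{t-1}\,|DF^{p-1}(F(0))| . \]
It is therefore enough to bound $|DF^{p-1}(F(0))|$. This is immediate if $p$ is
bounded.

The unbounded types are the following. There is a constant $b$ such that, at every
level with $p>b$, the central domain $V$ of $D_1$ satisfies
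\[ G=F^r\ \mbox{ with } r\le b,\qquad 0\notin G(V^1),\qquad N<\infty,\qquad
   p\le rN+b . \]
Here $N$ is arbitrary. Examples are the essentially period tripling types
\cite{hi}, whose windows accumulate on the saddle-node of period three.

We may assume $N\ge3$. The points $x_i=G^i(0)$ move monotonically away from $0$, and
$x_i\in V^1$ for $i\le N-1$. Since $r\le b$, we have $|G'(x)|\le C|x|^{t-1}$. As
there is no attracting cycle, $|x_1|\ge\kappa$, and so $|V^1|\ge\kappa$. The interval
$G(V^1)$ contains a component of $V\setminus V^1$, and $V$ is spacious. By (A),
$|G'(x)|\asymp|x|^{t-1}$ and $|G''(x)/G'(x)|\le C/|x|$ on $V^1$. In particular
$|x_2-x_1|\ge\kappa$.

The intervals between $x_i$ and $x_{i+1}$ have disjoint interiors. So $G^{N-2}$ has
bounded distortion between $x_1$ and $x_2$, and $|DG^{N-2}(x_1)|\le C$. The remaining
factors of $DF^{p-1}(F(0))$ come from at most $3b$ iterates of $F$, and are bounded.
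\hfill$\Box$

{\sl Proof of Corollary 1(b).} For each $p\ge3$ there is a renormalization type of
period $p$ with
\[ F^2(0)<F^3(0)<\cdots<F^{p-1}(0)<0<F(0). \]
Choose this type at level $m$, with $p_m\to\infty$. For every exponent $t$, the
family $\lambda-(1+\lambda)|x|^t$ is full, so it contains a map with these
combinatorics. Two such maps are topologically conjugate \cite[Ch.~II]{ms}.

If $F^2(0)\in D_k$, then $F^{k+2}(0)>0$. Hence $k\ge p_m-2$ at level $m$. By Lemma 6
the postcritical set is not uniformly perfect. By Theorem 2 the conjugacy is not
quasisymmetric when $t\ne s$. \hfill$\Box$

{\sl Proof of Corollary 2.} Fibonacci maps are persistently recurrent, and any two
in ${\cal U}$ are topologically conjugate. Nowicki and van Strien \cite[\S5]{ns},
using the estimates of \cite{bkns}, proved that there is $t_0$ with the following
property. If a Fibonacci map has negative Schwarzian derivative and exponent at
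least $t_0$, then $\omega$ is a Cantor set of bounded geometry. Such a set is
uniformly perfect, so Theorem 1 applies. \hfill$\Box$

\end{document}
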